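\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\orb}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Gd}{\check G}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\gm}{\mathfrak m}
\newcommand{\Nt}{\widetilde{\mathcal N}}
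\newcommand{\Sl}{\widetilde S}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}

\title{The cohomology of trigonometric Sklyanin systems\\
for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the torus-equivariant, compactly supported intersection cohomology
of the phase spaces of the trigonometric Sklyanin systems, together with its
weight filtration, for every complex reductive group and all singularity data.
The singular points of such a system are labeled by representations of the
Langlands dual group. The cohomology lives in a single parity, and its
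two-variable Poincar\'e series is given by a $(q,t)$-analogue of Kostant's
multiplicity formula, applied to the tensor product of the labels. The formula
contains Lusztig's $q$-analogue of the zero weight multiplicity, and it extends
the $q,t$-Catalan theorem of Galashin and Lam to all types and all highest
weights. It also determines the equivariant costalks of Gaitsgory's central
sheaves at the points of length zero. The proof identifies the cohomology with
the covariants of a Cohen--Macaulay module on the variety of commuting pairs in
the dual Lie algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

We determine in this paper the equivariant Betti numbers, and the weights, of
the phase spaces of the trigonometric Sklyanin systems, for an arbitrary complex
reductive group $G$.

Hurtubise and Markman \cite{HM} constructed elliptic Sklyanin systems for every
$G$. They found that a phase space is specified by finitely many points of the
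base curve, each labeled by an irreducible representation of the Langlands dual
group $\Gd$. In their work a label serves only to record the type of a
singularity. It is natural to ask whether the representations themselves can be
seen in the geometry of the phase space. We show that in the trigonometric case
they determine its cohomology. Let $R(\orb)$ be the phase space with singularity
data $\orb$, let $V$ be the tensor product of the labels, and let $T\subset G$
be a maximal torus. We prove the following.

\begin{enumerate}
\item
The $T$-equivariant compactly supported intersection cohomology of $R(\orb)$ is
concentrated in degrees of one parity. The dimensions of its weight-graded
pieces are given by an explicit alternating sum over the Weyl group, which
depends only on $V$ (Theorem \ref{thm-main}).
\item
These dimensions are the multiplicities of $V$ in a bigraded Cohen--Macaulay
module $M_\mu$, supported on commuting pairs in the Lie algebra of $\Gd$
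(Theorem \ref{thm-CM}). There is one such module for each class in the
fundamental group of the adjoint group of $G$.
\item
The same modules compute the equivariant costalk of every central sheaf on the
affine flag variety, at the point of length zero in its support
(Theorem \ref{thm-central}).
\end{enumerate}

Along the way we prove a vanishing theorem for twisted logarithmic forms on the
Springer resolution (Theorem \ref{thm-vanishing}). It is the source of the
parity statement.

Section \ref{sec-statement} contains the precise statements. In Section
\ref{sec-springer} we prove the vanishing theorem and construct the modules
$M_\mu$. In Section \ref{sec-hecke} we reduce to a single singular point and
realize $R(\orb)$ as a Milnor fiber. Section \ref{sec-category} transfers the
calculation to the dual group, and Section \ref{sec-proof} determines the
weights. Examples are collected in Section \ref{sec-examples}.

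The paper treats the trigonometric case only. We do not compute the cohomology
of the elliptic phase spaces of \cite{HM}. Equivariance is essential for the
parity statement, as the example $R(\orb)=\CC^\times$ already shows. When $T$
acts with finite stabilizers, we obtain the ordinary intersection cohomology of
the quotient (Corollary \ref{cor-PGL}).

\subsection{Hecke correspondences and the trigonometric phase spaces}

Our point of departure is the description of symplectic leaves in
\cite[Section 8]{HM}. One fixes a $G$-bundle on the elliptic curve and considers
its Hecke modifications of type $\orb$. They form a product of orbits in the
affine Grassmannian. A leaf is obtained by prescribing the isomorphism class of
the modified bundle, and dividing by the automorphisms of the fixed one.

In the trigonometric version, the elliptic curve is replaced by $\PP^1$, and the
bundles carry Borel reductions at $0$ and $\infty$. Each topological type then
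contains a single generic bundle, whose automorphism group is $T$. The variety
$R(\orb)$ consists of those modifications of the generic bundle of trivial type
which are again generic.

Suppose that the points are distinct and that the modified bundle has trivial
type as well. Then $R(\orb)$ is the space of rational maps
$\varphi:\PP^1\dashrightarrow G$, with singularities bounded by $\orb$, such that
\[
\varphi(0)\in B, \qquad \varphi(\infty)\in U^-.
\]
Here $B$ is a Borel subgroup and $U^-$ is the opposite unipotent subgroup. Up to
a finite cover, this is the phase space of the classical XXZ chain. These spaces
appear as multiplicative slices in the work of Finkelberg and Tsymbaliuk on
$K$-theoretic Coulomb branches \cite{FT}.

At the other extreme, suppose there is one singular point, with a minuscule
label. The modifications then form one of the flag varieties considered in
\cite[Section 10]{HM}, and $R(\orb)$ is its open projected Richardson variety
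\cite{HL}. The Poisson structure of $R(\orb)$ plays no role in the proofs below.

\subsection{Overview of the relationship with commuting varieties}

Two earlier results serve as models. The rational analogue of $R(\orb)$ is a
slice in the affine Grassmannian. Its intersection cohomology is pure, and was
computed by Lusztig and Kato \cite{Lu,Kat}. In the trigonometric case purity
fails, so a count of points no longer determines the Betti numbers. Galashin and
Lam \cite{GL} treated the case of $PGL(N)$ with one minuscule label, where
$R(\orb)$ is the top open positroid variety in a Grassmannian $\Gr(k,N)$. Using
knot homology, they showed that its mixed Hodge polynomial is given by a rational
$q,t$-Catalan number when $k$ and $N$ are coprime. They remark that they have no
direct explanation for the resulting vanishing of odd Betti numbers. Theorem
\ref{thm-vanishing} supplies one, valid in every type. Theorem \ref{thm-main}
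may also be compared with the formula proposed in \cite{HLR} for character
varieties of $GL(N)$. We are not aware of an earlier formula of this kind which
covers all reductive groups.

The bridge to the dual group is Bezrukavnikov's coherent description of the
affine Hecke category \cite{Be}. That commuting pairs govern traces on this
category was shown by Ben-Zvi, Nadler and Preygel \cite{BNP}. In type A, Gorsky
and Negu\c t \cite{GN2} proposed that the product of a Coxeter braid with a
lattice element should correspond to a Koszul complex on commuting triangular
matrices. The characters of those complexes are the expressions for Catalan
numbers found in \cite{GN1}. Related sheaves in type A are obtained from Hodge
modules in \cite{Ma,BLM}. For general $G$ and the trivial topological type, the
module $M_0$ and its character can be extracted from Ginzburg's theorem on the
isospectral commuting variety \cite{Gi}.

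We add three ingredients, each uniform in $G$. Every braid of length zero is
conjugate to the product of a partial Coxeter braid with a canonical lattice
element (Lemma \ref{lemma-conjugacy}). The derived fixed locus of that product
is described by logarithmic forms on the Springer resolution (Lemma
\ref{lemma-tangent}). Finally, these forms satisfy a hard Lefschetz theorem for
the symplectic form, which forces the relevant spectral sequence to degenerate.

\section{Statement of the main Theorem \ref{thm-main}}
\label{sec-statement}

Let $G$ be a semisimple group of adjoint type and of rank $r\geq1$; see Remark
\ref{rem-reductive} for reductive groups. Fix opposite Borel subgroups $B$ and
$B^-$, with intersection $T$ and Weyl group $W$. The co-character lattice
$\Lambda$ of $T$ is the weight lattice of $\Gd$. All roots below are roots of
$\Gd$. We denote by $\Pi\subset\Phi_+$ the simple and the positive roots, by $Q$
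the root lattice, and by $\rho$ the half sum of the positive roots. The height
$\hgt$ is the linear function equal to $1$ on $\Pi$. The irreducible
representation of $\Gd$ with highest weight $\lambda$ is $V_\lambda$.

Let $\Bun$ be the stack of $G$-bundles on $\PP^1$ with Borel reductions at $0$
and at $\infty$. By the Birkhoff decomposition, its points are indexed by the
extended affine Weyl group $\widetilde W=\Lambda\rtimes W$, and the codimension
of a point is its length. Each connected component thus has a unique open point,
whose automorphism group is $T$. We call these bundles \emph{generic}. The
trivial bundle $P_0$, with reductions $B$ at $0$ and $B^-$ at $\infty$, is
generic.

The singularity data $\orb$ consists of
\begin{enumerate}
\item points $z_1,\dots,z_k\in\CC^\times$, not necessarily distinct, and
\item dominant elements $\lambda_1,\dots,\lambda_k\in\Lambda$.
\end{enumerate}
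Set $V:=V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_k}$ and
$d:=2\sum\hgt(\lambda_i)$.

\begin{defi}
Let $Y(\orb)$ be the variety of chains
$P_0\dashrightarrow P_1\dashrightarrow\cdots\dashrightarrow P_k$, in which the
$i$-th arrow is a Hecke modification at $z_i$ of type at most $\lambda_i$. The
bundle $P_k$ inherits the two Borel reductions. The \emph{phase space}
$R(\orb)$ is the open subset of $Y(\orb)$ where $P_k$ is generic.
\end{defi}

The variety $Y(\orb)$ is irreducible and projective of dimension $d$. It is a
product of affine Schubert varieties when the $z_i$ are distinct. The group
$T=\mathrm{Aut}(P_0)$ acts on $Y(\orb)$ and preserves $R(\orb)$. We normalize the
intersection complex $\IC$ to be the constant sheaf, in degree $0$ and weight
$0$, on the smooth locus. With $j:R(\orb)\hookrightarrow Y(\orb)$, set
\[
\IH^i_{T,c}(R(\orb)) \ := \ H^i_T(Y(\orb),\,j_!\IC).
\]
These groups carry mixed Hodge structures \cite{Sa}. We record their weights in
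the series
\[
\cP(\orb;q,t) \ := \ \sum_{i,w}\dim \Gr^W_w\IH^i_{T,c}(R(\orb))\ 
q^{(i-w)/2}\,t^{(i-d)/2}.
\]

Every class in $\Lambda/Q=\pi_1(G)$ has a unique representative
\begin{equation}\label{eq-mu}
\mu=\sum_{\alpha\in\Pi}\epsilon_\alpha\,\alpha,\qquad 0\le\epsilon_\alpha<1.
\end{equation}
We call $\mu$ the \emph{fractional weight} of the class, and we set
$J:=\{\alpha\in\Pi:\epsilon_\alpha\neq0\}$. Define polynomials $P_J(\beta;q,t)$,
for $\beta\in Q$, by the expansion
\begin{equation}\label{eq-partition}
\sum_{\beta}P_J(\beta;q,t)\,e^\beta \ = \ 
\frac{\prod_{\alpha\in\Phi_+\setminus J}(1-qt\,e^\alpha)}
{\prod_{\alpha\in\Phi_+}(1-q\,e^\alpha)(1-t\,e^\alpha)}.
\end{equation}
For a dominant weight $\lambda$ in the class of $\mu$, set
\begin{equation}\label{eq-K}
K_\lambda(q,t) \ := \ \sum_{w\in W}(-1)^{\ell(w)}\,
P_J\big(w(\lambda+\rho)-(\mu+\rho);\,q,t\big).
\end{equation}

\begin{thm}\label{thm-main}
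Let $\mu$ be the fractional weight of the class of
$\lambda_1+\cdots+\lambda_k$. Then
\[
\cP(\orb;q,t) \ = \ \frac{q^{|J|/2}}{(1-t)^{r-|J|}}\ 
\sum_\lambda\,[V:V_\lambda]\,K_\lambda(q,t).
\]
In particular, $\IH^i_{T,c}(R(\orb))$ vanishes unless $i-d$ is even and
non-negative. The coefficient of $q^{a+|J|/2}t^b$ is the dimension of
$\Hom_{\Gd}(V,M_\mu^{a,b})$, where $M_\mu$ is the bigraded module of Theorem
\ref{thm-CM}.
\end{thm}

The Theorem is assembled in Section \ref{sec-proof} from Theorem \ref{thm-CM},
Propositions \ref{prop-fusion} and \ref{prop-milnor}, and Theorem
\ref{thm-central}. Since (\ref{eq-partition}) is symmetric in $q$ and $t$, we
get:

\begin{cor}
The series $K_\lambda(q,t)/(1-t)^{r-|J|}$ has non-negative coefficients. The
product $q^{-|J|/2}(1-t)^{r-|J|}\,\cP(\orb;q,t)$ is a polynomial, symmetric in
$q$ and $t$.
\end{cor}

The rational counterpart of Theorem \ref{thm-main} is the following.

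\begin{thm}[\cite{Lu,Kat}]\label{thm-lusztig}
Let $k=1$ and $\lambda_1=\lambda\in Q$. Replace $R(\orb)$ by the larger open
subset of $Y(\orb)$, on which the underlying bundle of $P_1$ is trivial. The
resulting series is $K_\lambda(0,t)/(1-t)^r$.
\end{thm}

Indeed, $K_\lambda(0,t)$ is Lusztig's analogue of the multiplicity of the zero
weight in $V_\lambda$. The rational answer is thus the pure part of the
trigonometric one.

\begin{rem}\label{rem-reductive}
For a connected reductive group, the varieties $Y(\orb)$ and $R(\orb)$ are those
of its adjoint group, and the center $Z$ acts trivially. The series is therefore
multiplied by $(1-t)^{-\dim Z}$. Theorem \ref{thm-main} holds as stated, with $r$
the rank of the reductive group, and with the $\lambda_i$ replaced by their
images in the adjoint group.
\end{rem}

\section{Logarithmic forms on the Springer resolution}
\label{sec-springer}

This section concerns only the group $\Gd$. In Section \ref{sec-fractional} we
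attach a normal crossing divisor to a fractional weight. The vanishing theorem
is proven in Section \ref{sec-vanishing} and applied in Section \ref{sec-CM}.

\subsection{Fractional weights}
\label{sec-fractional}

Fix $\mu$ and $J$ as in (\ref{eq-mu}). The fractional weight of the class of
$-\mu$ is
\[
\mu^* \ := \ \sum_{\alpha\in J}(1-\epsilon_\alpha)\,\alpha .
\]
It equals $-w_0\mu$, because $-w_0$ permutes $\Pi$ and acts by $-1$ on
$\Lambda/Q$. The following is well known; see \cite[Section 3]{BFM}.

\begin{lemma}\label{lemma-J}
Each connected component of $J$ has type $A_{N-1}$, for some $N$. Along it the
coefficients are congruent to $\epsilon,2\epsilon,\dots,(N-1)\epsilon$, where
$\epsilon$ has order $N$ in $\QQ/\ZZ$. In particular, $\hgt(\mu)=|J|/2$.
\end{lemma}

\begin{proof}
The part of $\mu$ supported on a component is a weight of that component, none
of whose root coordinates is an integer. The tables of fundamental weights show
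that no such weight exists outside type A. In type $A_{N-1}$ the coordinates of
a weight are congruent to $i\epsilon$, for $1\leq i<N$, with $N\epsilon\in\ZZ$.
None is an integer, if and only if $\epsilon$ has order $N$. Their fractional
parts then add up to $(N-1)/2$.
\end{proof}

Let $\cB$ be the flag variety of $\Gd$, and $n$ its dimension. Let
$\pi:\Nt=T^*\cB\to\gd$ be the Springer map and $\sigma$ the symplectic form. The
line bundle $\cO(\nu)$ on $\cB$ is normalized by $H^0(\cO(\nu))=V_\nu$, for
dominant $\nu$. We use the same symbol for its pullback to $\Nt$.

For a simple root $\alpha$, the relative tangent bundle of the $\PP^1$-fibration
$\cB\to\cB_\alpha$ is $\cO(\alpha)$. Its annihilator is a smooth divisor
$D_\alpha\subset\Nt$, with $\cO(-D_\alpha)\cong\cO(\alpha)$. The divisor
$D:=\sum_{\alpha\in J}D_\alpha$ is $\Gd$-invariant and has simple normal
crossings. For sufficiently divisible $N$ we have
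\begin{equation}\label{eq-root}
\cO(\mu)^{\otimes N} \ \cong \ \cO\Big(-\sum_{\alpha\in J}N\epsilon_\alpha D_\alpha\Big).
\end{equation}
Set $\cE^p_\mu:=\Omega^p_{\Nt}(\log D)\otimes\cO(\mu)$. Since
$\cO(\mu+\mu^*)\cong\cO(-D)$, wedge product is a perfect pairing
\begin{equation}\label{eq-pairing}
\cE^p_\mu\otimes\cE^{2n-p}_{\mu^*} \ \longrightarrow \ \omega_{\Nt}.
\end{equation}

\subsection{A vanishing theorem}
\label{sec-vanishing}

\begin{thm}\label{thm-vanishing}
The homomorphism $\sigma^k:R\pi_*\cE_\mu^{n-k}\to R\pi_*\cE_\mu^{n+k}$ is an
isomorphism for all $k\geq1$. Moreover, $R^j\pi_*\cE^p_\mu=0$ for $j>p$.
\end{thm}

For $\mu=0$ the first statement holds before taking direct images, and the
second is a known property of symplectic resolutions \cite{Kal}. For $\mu\neq0$
the homomorphism $\sigma^k$ degenerates along $D$. Other hard Lefschetz theorems
for a symplectic form can be found in \cite{Sch,Xi}.

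We argue by induction over Slodowy slices; see \cite{GG} for the facts recalled
next. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\gd$, possibly zero. Set
$S:=e+\ker(\mathrm{ad}\,f)$ and $\Sl:=\pi^{-1}(S)$. The action map
$\Gd\times S\to\gd$ is smooth. Hence $\pi$ is transversal to $S$, and $D$
restricts to a normal crossing divisor on $\Sl$, again denoted $D$. The variety
$\Sl$ is symplectic of dimension $2m$, where $m=\dim\pi^{-1}(e)$, and it is
semismall over its image. There is an action of $\CC^\times$, through the product
of $\Gd$ with the dilations, which contracts $S$ to $e$. Functions on $S$ have
non-negative weights, and $\sigma$ has weight $2$.

We twist the action on $\cO(\mu)$ by a rational character, so that
(\ref{eq-root}) becomes equivariant, and do the same for $\mu^*$. Weights are
then rational numbers. Set
$\cE^p_S:=\Omega^p_{\Sl}(\log D)\otimes\cO(\mu)$ and
\[
H^{p,j}:=H^j(\Sl,\cE^p_S),\qquad H_e^{p,j}:=H^j_{\pi^{-1}(e)}(\Sl,\cE^p_S).
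\]

\begin{lemma}\label{lemma-weights}
\begin{enumerate}
\item $H^{p,j}$ vanishes for $p+j>2m$. Its weights are $\geq0$, and they are
$>0$ if $p>m$.
\item $H_e^{p,j}$ vanishes for $p+j<2m$. Its weights are $\leq0$, and they are
$<0$ if $p<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By local duality and the analogue of (\ref{eq-pairing}) on $\Sl$, the space
$H_e^{p,j}$ is the graded dual of the space $H^{2m-p,2m-j}$ formed with $\mu^*$.
So it suffices to prove part 1.

The isomorphism (\ref{eq-root}) endows $\cO(\mu)$ with a logarithmic connection,
with finite monodromy and residues $\epsilon_\alpha\in(0,1)$. Let $\cL$ be the
extension by zero to $\Sl$ of its local system. The local monodromies are
non-trivial, so $\cL$ is also the derived direct image from $\Sl\setminus D$.
Hence both $\cL[2m]$ and its Verdier dual are sheaves placed in degree $-2m$.
Semismallness implies that $R\pi_*\cL[2m]$ is perverse.

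Now $\cL[2m]$ is a summand of a Hodge module, whose graded de Rham complexes are
$\cE^p_S[2m-p]$. The graded de Rham complex commutes with projective direct
images, and for a Hodge module it lies in degrees $\leq0$ \cite{Sa}. Thus
$R^j\pi_*\cE^p_S=0$ for $j>2m-p$. As $S$ is affine, the vanishing follows.

We turn to the weights. Filter $\Sl$ by the attracting sets $F^+$ of the
components $F$ of the fixed locus. Let $N_+$ and $N_-$ be the attracting and
repelling parts of the normal bundle of $F$. Filter the local cohomology along
$F^+$, first by the order of the pole and then by the order of vanishing along
$F$. We see that every weight of $H^{p,j}$ occurs in a fiber of
\begin{equation}\label{eq-BB}
\cE^p_S|_F\otimes\Sym(N_+^*)\otimes\Sym(N_-)\otimes\det N_- .
\end{equation}

At a point of $F$ choose coordinates $u_1,\dots,u_{2m}$, of weights $w_i$, such
that the branches of $D$ are coordinate hyperplanes. Set
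$\epsilon_i:=\epsilon_\alpha$ if $u_i$ defines $D_\alpha$, and $\epsilon_i:=0$
otherwise. The fiber of (\ref{eq-BB}) has a basis of formal monomials
$\eta\prod u_i^{n_i+\epsilon_i}$. Here $\eta$ is a wedge product of $p$ of the
forms $du_i/u_i$ (for $\epsilon_i\neq0$) and $du_i$ (for $\epsilon_i=0$), and
\[
n_i\geq0 \ \text{ if } w_i>0,\qquad n_i=0 \ \text{ if } w_i=0,\qquad
n_i\leq-1 \ \text{ if } w_i<0.
\]
The index $i$ contributes $w_i(n_i+1)$ to the weight, if $\epsilon_i=0$ and
$du_i$ occurs in $\eta$. Otherwise it contributes $w_i(n_i+\epsilon_i)$. Every
contribution is non-negative. It is positive if $w_i>0$ and $i$ occurs in $\eta$.

The number of indices with $w_i\leq0$ is the dimension of the repelling set of
$F$. That set lies in $\pi^{-1}(e)$, so the number is at most $m$. If $p>m$, then
$\eta$ involves an index with $w_i>0$, and the weight is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-vanishing}]
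Lemma \ref{lemma-weights}, with $e=0$, gives $R^j\pi_*\cE^p_\mu=0$ for $p+j>2n$.
This proves the second statement for $p\geq n$. For $p<n$ the second statement
then follows from the first.

Call $x\in\gd$ \emph{good} if all the maps $\sigma^k$ of the Theorem induce
isomorphisms on the derived fibers at $x$. By Nakayama's Lemma, we must show that
every point is good. The other points form a closed invariant subset of the
nilpotent cone. Assume that it is non-empty, and choose $e$ in one of its orbits
of maximal dimension. Every nilpotent element of $S\setminus\{e\}$ has an orbit
of larger dimension. Hence all points of $S\setminus\{e\}$ are good.

\medskip\noindent
{\bf Step I:} We show that $x\in S$ is good, if and only if the maps
\begin{equation}\label{eq-slice-lefschetz}
\sigma^k \ : \ R\pi_*\cE_S^{m-k} \ \longrightarrow \ R\pi_*\cE_S^{m+k},
\qquad k\geq1,
\end{equation}
induce isomorphisms on the derived fibers at $x$, taken over $S$.

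The slice is cut out by linear functions, given by pairing with
$\gm:=[f,\gd]$. Their Poisson brackets at $x$ define the form
$\sigma_x(u,v)=\langle x,[u,v]\rangle$ on $\gm$, which is non-degenerate for all
$x\in S$. Their Hamiltonian vector fields are given by the action of $\gm$. These
fields are tangent to $D$, and they span the symplectic orthogonal of the tangent
bundle of $\Sl$. Therefore
\[
\Omega^1_{\Nt}(\log D)|_{\Sl} \ = \ \Omega^1_{\Sl}(\log D)\ \oplus\ (\gm^*\otimes\cO).
\]
Up to sign, $\sigma$ is the sum of the symplectic form of $\Sl$ and the pullback
of the family $\sigma_x$.

Let $A$ and $A_S$ be the total cohomologies of the derived fibers at $x$ of
$\bigoplus_pR\pi_*\cE^p_\mu$ and of $\bigoplus_pR\pi_*\cE^p_S$. They are finite
dimensional and graded by $p$. Transversal base change yields
$A=A_S\otimes\bigwedge\gm^*$, with $\sigma$ acting as
$\sigma\otimes1\pm1\otimes\sigma_x$. The second factor satisfies hard Lefschetz,
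with middle degree $n-m$. Decompose $A_S$ into graded Jordan blocks for $\sigma$.
By the Clebsch--Gordan rule, a block centered in degree $m+s$ gives rise to
blocks of $A$ centered in degree $n+s$. Hard Lefschetz means that only $s=0$
occurs, and the claim follows.

\medskip\noindent
{\bf Step II:} Fix $k\geq1$. By Step I, the cone of (\ref{eq-slice-lefschetz})
is supported at $e$. Its cohomology is thus the same with or without supports at
$e$. Denote by $C^j_w$ the part of degree $j$ and weight $w$. We get two exact
sequences
\[
H^{m+k,j}_w\to C^j_w\to H^{m-k,j+1}_{w-2k},
\qquad
(H_e^{m+k,j})_w\to C^j_w\to (H_e^{m-k,j+1})_{w-2k}.
\]
We apply Lemma \ref{lemma-weights}. If $w\leq0$, both outer terms of the first
sequence vanish. If $w\geq2k$, both outer terms of the second vanish.

Suppose that $0<w<2k$ and $C^j_w\neq0$. The right term of the first sequence
vanishes, so $H^{m+k,j}\neq0$ and $j\leq m-k$. The left term of the second
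sequence vanishes, so $H_e^{m-k,j+1}\neq0$ and $j\geq m+k-1$. These inequalities
are incompatible with $k\geq1$.

The cone therefore vanishes. By Step I the point $e$ is good, which is a
contradiction.
\end{proof}

\subsection{A Cohen--Macaulay module}
\label{sec-CM}

The action of $\gd$ on $\Nt$ is tangent to $D$. It defines a section $v$, over
$\Nt\times\gd$, of the pullback of the logarithmic tangent bundle. Consider the
twisted Koszul complex
\[
\cC_\mu \ := \ \big[\,\cE^{2n}_\mu\boxtimes\cO_{\gd}\to\cdots\to
\cE^1_\mu\boxtimes\cO_{\gd}\to\cE^0_\mu\boxtimes\cO_{\gd}\,\big],
\]
in degrees $-2n,\dots,0$, whose differential is contraction with $v$. It has two
gradings. The degree $a$ is the weight for the dilation of the fibers of
$\Nt\to\cB$. Here fiberwise linear functions have weight $1$, and $\cO(\mu)$ is
pulled back from $\cB$. The degree $b$ is the sum of the form degree and the
polynomial degree on the factor $\gd$. We denote by $\cC_{\mu,b}$ the part of
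degree $b$; it is a finite complex of vector bundles on $\Nt$.

\begin{thm}\label{thm-CM}
The complex $R\Gamma(\Nt\times\gd,\cC_\mu)$ has cohomology only in degree $0$.
This cohomology $M_\mu=\bigoplus M_\mu^{a,b}$ is a Cohen--Macaulay module over
$\CC[\gd\times\gd]$, supported on commuting pairs $(x,y)$ with $x$ nilpotent.
For every dominant $\lambda$ in the class of $\mu$,
\[
\sum_{a,b}\,[M_\mu^{a,b}:V_\lambda]\ q^at^b \ = \ \frac{K_\lambda(q,t)}{(1-t)^{r-|J|}}.
\]
\end{thm}

\begin{proof}
Let $\mathcal M_\mu$ be the direct image of $\cC_\mu$ on $\gd\times\gd$. It lies
in degrees $\leq0$, by Theorem \ref{thm-vanishing}. The complex $\cC_\mu$ is exact
where $v\neq0$. Hence $\mathcal M_\mu$ is supported on the set of commuting pairs
with $x$ nilpotent. This set has codimension $\dim\gd$, because there are
finitely many nilpotent orbits. The pairing (\ref{eq-pairing}) and Grothendieck
duality give
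\[
\mathcal M_{\mu} \ \cong \ R\mathcal{H}om(\mathcal M_{\mu^*},\cO_{\gd\times\gd})[\dim\gd].
\]
The right hand side lies in degrees $\geq0$, by the two facts just proven,
applied to $\mu^*$. So $\mathcal M_\mu$ and its dual are both sheaves, and they
are Cohen--Macaulay.

The character of $M_\mu$ is now an Euler characteristic. Write $e^\nu$ for the
class of $\cO(\nu)$ in equivariant $K$-theory. The residue sequence gives
\[
[\Omega^1_{\Nt}(\log D)]=\sum_{\alpha\in\Phi_+}(e^{-\alpha}+qe^\alpha)
+\sum_{\alpha\in J}(1-qe^\alpha),
\]
while $[\gd^*\otimes\cO]=r+\sum_{\alpha\in\Phi_+}(e^{-\alpha}+e^\alpha)$.
Consequently,
\[
\sum_b[\cC_{\mu,b}]\,t^b \ = \ \frac{e^\mu}{(1-t)^{r-|J|}}\cdot
\frac{\prod_{\alpha\in\Phi_+\setminus J}(1-qt\,e^\alpha)}
{\prod_{\alpha\in\Phi_+}(1-t\,e^\alpha)}.
\]
Pushing forward to $\cB$ multiplies this by
$\prod_{\alpha\in\Phi_+}(1-qe^\alpha)^{-1}$. By Bott's Theorem, the multiplicity
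of $V_\lambda$ in $\chi(\cB,\cO(\nu))$ is $(-1)^{\ell(w)}$ if
$\nu+\rho=w(\lambda+\rho)$, and is zero if there is no such $w$. The formula
follows.
\end{proof}

\section{Hecke modifications and central sheaves}
\label{sec-hecke}

We write $Y_\lambda$, $R_\lambda$ and $\cP_\lambda$, when $\orb$ consists of the
single point $z=1$ with label $\lambda$. In Section \ref{sec-moving} we reduce
Theorem \ref{thm-main} to this case, over a finite field. In Section
\ref{sec-milnor} we relate $R_\lambda$ to the affine flag variety.

\subsection{Moving the singular points}
\label{sec-moving}

\begin{prop}\label{prop-fusion}
$\cP(\orb;q,t)=\sum_\lambda[V:V_\lambda]\,\cP_\lambda(q,t)$.
\end{prop}

\begin{proof}
We show first that the left hand side does not depend on the points $z_i$. This
is an instance of the local constancy of Hecke functors \cite{NY}, and we give
the short argument available here.

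Let $X$ be a smooth variety. Call a bounded constructible complex on
$\Bun\times X$ \emph{admissible}, if its pullback to $\{P\}\times X$ has locally
constant cohomology for each point $P$ of $\Bun$, and vanishes for all but
finitely many $P$. The automorphism groups in $\Bun$ are connected. So every
admissible complex is built, by shifts and cones, from objects
$\QQ_P\boxtimes L$. Here $\QQ_P$ is the extension by zero of the constant sheaf
on the stratum $P$, and $L$ is a local system on $X$.

The Hecke functor $H_\lambda$ integrates a complex against $\IC$, over the
modifications of type at most $\lambda$ at a variable point of $\CC^\times$. It
takes $\QQ_P\boxtimes L$ to $H_\lambda(\QQ_P)\boxtimes L$. The stalk of
$H_\lambda(\QQ_P)$ at $(P',z)$ is the compactly supported cohomology, with
coefficients in $\IC$, of the space of modifications of $P'$ at $z$ which are
isomorphic to $P$. Both $P$ and $P'$ reduce to $T$, and so are equivariant for
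the rotation of $\PP^1$. The rotation thus trivializes this family over
$\CC^\times$. It follows that $H_\lambda$ takes admissible complexes on
$\Bun\times X$ to admissible complexes on $\Bun\times\CC^\times\times X$.

Apply $H_{\lambda_k},\dots,H_{\lambda_1}$ in turn to the extension by zero of the
constant sheaf on the generic points, and restrict to the stratum of $P_0$. We
find that the groups $\IH^i_c(R(\orb))$, and hence also the groups
$\IH^i_{T,c}(R(\orb))$, form local systems on $(\CC^\times)^k$. They underlie
mixed Hodge modules, and so are variations of mixed Hodge structure. The ranks
of their weight-graded pieces are therefore constant.

We may now take all $z_i=1$. The geometric Satake equivalence \cite{MV}
decomposes the direct image of $\IC$, under the convolution map from $Y(\orb)$ to
the affine Grassmannian, as
\[
\bigoplus_\lambda\IC_{Y_\lambda}[2\hgt(\lambda)-d]\otimes E_\lambda .
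\]
The space $E_\lambda$ has dimension $[V:V_\lambda]$, and it is pure of weight
$d-2\hgt(\lambda)$ by the decomposition theorem. The subset $R(\orb)$ is the
inverse image of the generic locus. Both $i$ and $w$ are shifted by
$d-2\hgt(\lambda)$, so each summand contributes $[V:V_\lambda]\cP_\lambda$.
\end{proof}

The pair $(Y_\lambda,R_\lambda)$ is defined over $\ZZ$. Each coefficient of
$\cP_\lambda$ may be computed over a finite field of sufficiently large
characteristic, using $\ell$-adic cohomology and Frobenius weights. For constant
coefficients this is the usual comparison \cite{De}, applied to finite
dimensional approximations of the Borel construction. For $\IC$ it follows by
induction over all Iwahori Schubert varieties in $Y_\lambda$. Indeed, in both
theories the constant sheaf on a Bott--Samelson resolution pushes forward to a
pure complex, whose summands are shifted intersection complexes with the same
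multiplicities.

From now on, until Section \ref{sec-examples}, we work over the algebraic closure
of a field with $\kappa$ elements. We identify $\overline\QQ_\ell$ with $\CC$.

\subsection{The phase space as a Milnor fiber}
\label{sec-milnor}

Let $I\subset G[[z]]$ be the Iwahori subgroup defined by $B$, and set
$\Fl:=G((z))/I$. Consider the family over $\mathbb A^1$, whose fiber over $z_0$
classifies $G$-bundles on $\PP^1$ with a trivialization away from $z_0$ and a
Borel reduction at $0$. The fiber over $0$ is $\Fl$. The fiber over $z_0\neq0$
contains the variety of modifications of $P_0$ at $z_0$ of type at most
$\lambda$. Let $\cY$ be the closure of the union of these varieties. It is
projective over $\mathbb A^1$.

The \emph{central sheaf} $\cZ_\lambda$ is the sheaf of nearby cycles of $\IC[d]$
on $\cY$, where $d=2\hgt(\lambda)$. Gaitsgory \cite{Ga} proved that it is an
$I$-equivariant perverse sheaf on $\Fl$, that it is central for convolution, and
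that its monodromy is unipotent. Bounds on its weights were obtained in
\cite{GH}.

Let $\tau\in\widetilde W$ be the element of length zero with the same image as
$\lambda$ in $\Lambda/Q$. It is the unique $I$-fixed point in its component of
$\Fl$, and so it belongs to $\cY$. Denote the skyscraper sheaf at $\tau$ by
$\nabla_\tau$. All $\Ext$ groups on $\Fl$ are taken in the equivariant derived
category $D_I(\Fl)$. Thus $\Ext^*(\nabla_\tau,\cZ_\lambda)$ is the
$T$-equivariant cohomology of the costalk of $\cZ_\lambda$ at $\tau$.

\begin{prop}\label{prop-milnor}
The variety $R_\lambda$ is non-empty, and there is an isomorphism
\[
\IH^{d+i}_{T,c}(R_\lambda) \ \cong \ \Ext^i(\nabla_\tau,\cZ_\lambda).
\]
It commutes with Frobenius, for suitable Weil structures on the two sheaves.
\end{prop}

\begin{proof}
The trivialization at $\infty$ provides a reduction to $B^-$, and so a morphism
$\cY\to\Bun$. Let $\cU$ be the inverse image of the generic locus. It is open and
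contains $\tau$. Its fibers over $z_0\neq0$ are all isomorphic to $R_\lambda$,
which is therefore non-empty.

Consider Kashiwara's flag scheme \cite{Kas}, which classifies bundles with a
Borel reduction at $0$ and a trivialization on the formal disc at $\infty$. It is
separated. The generic locus in each of its components is a free orbit of the
pro-unipotent radical $\widehat U$ of the Iwahori subgroup at $\infty$. The
variety $\cY$ maps to the product of $\mathbb A^1$ with this scheme. The map is
proper. It is injective, since a trivialization is determined by its expansion at
$\infty$. Restricting to the generic locus, we get a finite injective morphism
\[
\cU \ \longrightarrow \ \mathbb A^1\times\widehat U,\qquad \tau\mapsto(0,1).
\]
In particular, $\cU$ is affine.

Let $\gamma$ be the one-parameter group, which is the product of a regular
co-character of $T$ contracting $U^-$ with a high power of the rotation of
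$\PP^1$. We take the exponent prime to $\kappa$. Then $\gamma$ commutes with $T$,
and it contracts both $\mathbb A^1$ and $\widehat U$. Hence it contracts $\cU$ to
$\tau$.

For a $\gamma$-equivariant complex on $\cU$, the stalk at $\tau$ is the global
cohomology \cite{Sp}. Apply this to the direct image of $\IC$ under
\[
R_\lambda\times\mathbb G_m\to\cU,\qquad (x,s)\mapsto\gamma(s^N)x,
\]
and pass to the limit over $N$ prime to $\kappa$. These maps are the pullbacks of
a cofinal system of Kummer covers of $\mathbb A^1\setminus\{0\}$. On one side we
obtain the stalk of the nearby cycles, since their monodromy is unipotent. On the
other side we obtain $R\Gamma(R_\lambda,\IC)$. The identification takes place in
the $T$-equivariant derived category of a point, and is defined over the finite
field. By Verdier duality, the costalk of $\cZ_\lambda$ at $\tau$ is
$R\Gamma_c(R_\lambda,\IC)[d]$, up to a Tate twist. It remains to take equivariant
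cohomology.
\end{proof}

\section{The affine Hecke category}
\label{sec-category}

We prove in this section:

\begin{thm}\label{thm-central}
Let $\mu$ be the fractional weight of the class of $\lambda$. The group
$\Ext^i(\nabla_\tau,\cZ_\lambda)$ vanishes for odd $i$, and
\[
\Ext^{2b}(\nabla_\tau,\cZ_\lambda) \ \cong \ 
\bigoplus_a\big(V_\lambda\otimes M_{\mu^*}^{a,b}\big)^{\Gd}.
\]
\end{thm}

Since $\cZ_\lambda$ is central, we may replace $\nabla_\tau$ by any conjugate. A
convenient one is found in Section \ref{sec-length-zero}. We recall
Bezrukavnikov's equivalence in Section \ref{sec-equivalence}, and carry out the
calculation in Section \ref{sec-fixed}.

\subsection{Elements of length zero}
\label{sec-length-zero}

For $y\in\widetilde W$, let $\nabla_y$ be the costandard perverse sheaf of the
corresponding Schubert cell. These objects are invertible under convolution, and
$\nabla_y\nabla_{y'}\cong\nabla_{yy'}$ when the lengths add. Denote translation by
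$\nu$ by $t_\nu$. The Wakimoto sheaves $\theta_\nu$ are determined by
$\theta_{\nu+\nu'}\cong\theta_\nu\theta_{\nu'}$, and by
$\theta_\nu=\nabla_{t_\nu}$ for dominant $\nu$. For a simple reflection
$s=s_\alpha$ we have the relations of the affine braid group
\cite[Section 3.2]{Mac}:
\begin{equation}\label{eq-bernstein}
\nabla_s\theta_\nu\cong\theta_\nu\nabla_s \ \text{ if } \langle\nu,\alpha^\vee\rangle=0,
\qquad
\theta_\nu\cong\nabla_s\theta_{s\nu}\nabla_s \ \text{ if } \langle\nu,\alpha^\vee\rangle=1.
\end{equation}

\begin{lemma}\label{lemma-conjugacy}
Let $\mu$ be a fractional weight, and $\tau$ the element of length zero in the
class of $-\mu$. For a suitable ordering $s_1,\dots,s_l$ of the reflections in
the roots of $J$, the object $\nabla_\tau$ is conjugate to
$\nabla_{s_1}\cdots\nabla_{s_l}\,\theta_{-\mu}$ in the affine braid group.
\end{lemma}

\begin{proof}
We measure lengths from the fundamental alcove $A_0$ in the dominant chamber. The
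opposite convention is related to this one by an anti-automorphism fixing every
$\nabla_s$ and $\theta_\nu$, which only reverses the ordering.

Following the theory of alcove walks \cite{Ra}, set
$X(t_\nu w):=\theta_\nu\nabla_{w^{-1}}^{-1}$, for $\nu\in\Lambda$ and $w\in W$.
Clearly $X(t_\nu y)=\theta_\nu X(y)$. We claim that, for $s=s_\alpha$,
\begin{equation}\label{eq-strip}
X(sy)=\nabla_s^{-1}X(y),\quad\text{whenever } 0<\alpha^\vee<1 \text{ on } yA_0 .
\end{equation}
Indeed, write $y=t_\nu w$. Either $\langle\nu,\alpha^\vee\rangle=0$ and $sw>w$, or
$\langle\nu,\alpha^\vee\rangle=1$ and $sw<w$. In these two cases
(\ref{eq-strip}) is the first, respectively the second, relation in
(\ref{eq-bernstein}).

If $\tau'=t_\nu w$ has length zero, then $\nu$ is dominant and
$\theta_\nu=\nabla_{\tau'}\nabla_{w^{-1}}$. Thus $X(\tau')=\nabla_{\tau'}$.
Applying (\ref{eq-strip}) along a reduced word in $W$, and then translating, we
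get
\begin{equation}\label{eq-right}
X(y\tau')=X(y)\nabla_{\tau'},\qquad y\in\widetilde W.
\end{equation}

Number the roots $\alpha_1,\dots,\alpha_l$ of $J$, running through each component
from one end to the other. Set $c:=s_1\cdots s_l$ and
$\beta_i:=s_l\cdots s_{i+1}\alpha_i$. For $\xi\in\Lambda\otimes\mathbb R$ we have
\[
\xi-c\xi=\sum_i\langle\xi,\beta_i^\vee\rangle\,\alpha_i .
\]
The $\beta_i$ form a basis of the span of $J$. Let $\xi$ be a general solution of
the equations $\langle\xi,\beta_i^\vee\rangle=\epsilon_{\alpha_i}$. Then $\xi$ is
fixed by $t_\mu c$.

The point $\xi$ lies on no affine root hyperplane. For roots outside the span of
$J$, this holds because $\xi$ is general. Consider a component of $J$, of type
$A_{N-1}$. The class of $\langle\xi,\beta^\vee\rangle$ modulo $\ZZ$ is constant on
$c$-orbits of roots $\beta$, since $\xi-c\xi\in\Lambda$. The simple roots of the
component lie in one $c$-orbit. The last of them satisfies $\alpha_i=\beta_i$, so
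their common class has order $N$, by Lemma \ref{lemma-J}. A positive root of the
component has height less than $N$, and so its class is non-zero.

Hence $\xi$ lies in an alcove $yA_0$, and $t_\mu cy=y\tau'$ for some $\tau'$ of
length zero. Comparing classes in $\Lambda/Q$, we see that $\tau'=\tau^{-1}$. The
coroot $\alpha_i^\vee$ takes the value $\epsilon_{\alpha_i}\in(0,1)$ at
$s_{i+1}\cdots s_l\xi$. We may thus apply (\ref{eq-strip}) $l$ times, and then
(\ref{eq-right}):
\[
\theta_\mu\nabla_{s_1}^{-1}\cdots\nabla_{s_l}^{-1}X(y)=X(t_\mu cy)=X(y)\nabla_\tau^{-1}.
\]
The Lemma follows by taking inverses and reversing the numbering.
\end{proof}

\subsection{Bezrukavnikov's equivalence}
\label{sec-equivalence}

Let $\St$ be the derived fiber product $\Nt\times_{\gd}\Nt$, and
$\Delta:\Nt\to\St$ the diagonal. For a simple root $\alpha$, the divisor
$D_\alpha$ is a $\PP^1$-bundle over $T^*\cB_\alpha$. Let $\Gamma_\alpha$ be the
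reduced union of the diagonal with $D_\alpha\times_{T^*\cB_\alpha}D_\alpha$. It is
a closed subscheme of $\St$.

\begin{thm}[\cite{Be}]\label{thm-bez}
There is a monoidal equivalence $\mathsf F$, from $D_I(\Fl)$ to the bounded
derived category of $\Gd$-equivariant coherent sheaves on $\St$, with the
following properties.
\begin{enumerate}
\item $\mathsf F(\cZ_\lambda)\cong V_\lambda\otimes\Delta_*\cO$ and
$\mathsf F(\theta_\nu)\cong\Delta_*\cO(\nu)$.
\item $\mathsf F(\nabla_{s_\alpha})\cong\cO_{\Gamma_\alpha}$.
\item $\mathsf F$ intertwines Frobenius with the dilation of $\St$ by the scalar
$\kappa^{\pm1}$.
\end{enumerate}
\end{thm}

The equivalence is \cite[Theorem 1]{Be}, and part 1 is built into its
construction. Parts 2 and 3 are in \cite[Section 11]{Be}; the kernels
$\cO_{\Gamma_\alpha}$ are those of the braid group action in \cite{BR}. Part 2 is
stated in \cite{Be} after direct image under a closed embedding of $\St$. That
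direct image is exact, conservative, and fully faithful on sheaves, so the two
statements agree. The sign in part 3 is a matter of convention, and will be fixed
in Section \ref{sec-proof}.

\subsection{A derived fixed locus}
\label{sec-fixed}

Fix a fractional weight $\mu$ and an ordering $\alpha_1,\dots,\alpha_l$ of $J$.
All fiber products in this section are derived. Set
\[
\Gamma:=\Gamma_{\alpha_1}\times_{\Nt}\cdots\times_{\Nt}\Gamma_{\alpha_l},
\]
with $\Gamma=\Nt$ if $J$ is empty. Let $g:\Gamma\to\St$ be the composition map of
the groupoid $\St$. The equivalence $\mathsf F$ takes
$\nabla_{s_1}\cdots\nabla_{s_l}\theta_{-\mu}$ to
\[
\mathcal A_\mu \ := \ g_*\cO_\Gamma\otimes pr_2^*\cO(-\mu).
\]
The reflections $s_i$ are distinct, so their Bott--Samelson variety embeds in
$\cB\times\cB$. Hence $g$ is a closed embedding on the underlying classical
schemes. The diagonals define a morphism $\iota:\Nt\to\Gamma$, with
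$g\iota=\Delta$. We denote tangent bundles by $\cT$ and tangent complexes by
$\TT$.

\begin{lemma}\label{lemma-tangent}
The complex $\iota^*\TT_{\Gamma/\St}$ is isomorphic to
\[
\Omega^1_{\Nt}(\log D) \ \longrightarrow \ \gd^*\otimes\cO,
\]
placed in degrees $1$ and $2$, where the map is the transpose of the action. The
isomorphism is $\Gd$-equivariant, and it raises the dilation weight by $1$.
\end{lemma}

\begin{proof}
Regard $\Gamma$, $\Gamma_\alpha$ and $\St$ as schemes over $\Nt$, via the first
projection. Then $\iota^*\TT_{\Gamma/\St}[1]$ is the cone of
\begin{equation}\label{eq-differential}
\iota^*\TT_{\Gamma/\Nt} \ \longrightarrow \ \Delta^*\TT_{\St/\Nt} \ = \ 
[\,\cT_{\Nt}\xrightarrow{d\pi}\gd\otimes\cO\,],
\end{equation}
where the last complex is in degrees $0$ and $1$. Let $N_\alpha$ be the
restriction of $\TT_{\Gamma_\alpha/\Nt}$ to the diagonal. Inserting the diagonal
in the other factors maps $\Gamma_\alpha$ to $\Gamma$, over $\St$. The induced map
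$\bigoplus_{\alpha\in J}N_\alpha\to\iota^*\TT_{\Gamma/\Nt}$ is an isomorphism,
because $\Gamma\to\Nt$ is a composite of base changes of the maps
$\Gamma_\alpha\to\Nt$.

The scheme $\Gamma_\alpha$ is a Cartier divisor in the $\PP^1$-bundle
$\Nt\times_{\cB_\alpha}\cB$ over $\Nt$. It is the sum of the diagonal section and
the inverse image of $D_\alpha$. Therefore
\[
N_\alpha \ = \ [\,\cO(\alpha)\to\cO(\alpha)(D_\alpha)\,] \ \cong \ \cO_{D_\alpha}[-1].
\]
Compose (\ref{eq-differential}) with the projection to $\cT_{\Nt}$. The cone of
the composite is a sheaf $E$, which is an extension
\[
0\to\cT_{\Nt}\to E\to\bigoplus_{\alpha\in J}\cO_{D_\alpha}\to0 .
\]
By the octahedral axiom, the cone of (\ref{eq-differential}) is a complex
$[E\to\gd\otimes\cO]$, in degrees $0$ and $1$, whose differential extends $d\pi$.

We identify $E$. The component of its extension class in
\[
\Ext^1(\cO_{D_\alpha},\cT_{\Nt}) \ = \ 
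\Hom\big(\cO(-D_\alpha)|_{D_\alpha},\,\cT_{\Nt}|_{D_\alpha}\big)
\]
is the map induced on $H^0$ of the derived restriction of $N_\alpha$ to
$D_\alpha$. This $H^0$ is the tangent line to the fiber of $\Gamma_\alpha\to\Nt$,
and the map is the differential of the second projection. So the class is an
isomorphism onto the tangent line to the fibers of $D_\alpha\to T^*\cB_\alpha$.
That line is the kernel of $\sigma|_{D_\alpha}$, and $\sigma$ identifies it with
the conormal line of $D_\alpha$.

On the other hand, the inclusions of the conormal lines form the class of the
residue sequence of $\Omega^1_{\Nt}(\log D)$. Hence
$\sigma:\cT_{\Nt}\to\Omega^1_{\Nt}$ extends to an isomorphism
$E\cong\Omega^1_{\Nt}(\log D)$. The extension is unique, and so it is equivariant
in the same sense as $\sigma$, which has dilation weight $1$. Finally, $\pi$ is
the moment map. Thus $\sigma$ and the Killing form carry $d\pi$ to the transpose
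of the action, up to sign. The two differentials then agree away from $D$, and so
everywhere.
\end{proof}

\begin{prop}\label{prop-ext}
For a representation $V$ of $\Gd$, the group
$\Ext^i(\mathcal A_\mu,V\otimes\Delta_*\cO)$ vanishes for odd $i$. For $i=2b$ it
is isomorphic to $\bigoplus_a(V\otimes M_\mu^{a,b})^{\Gd}$, and the summand
indexed by $a$ has dilation weight $a-b$.
\end{prop}

\begin{proof}
By adjunction, the groups in question are the $\Gd$-invariants in the cohomology
of
\[
R\Hom_{\Nt}\big(\Delta^*g_*\cO_\Gamma,\ V\otimes\cO(\mu)\big).
\]
By base change, $\Delta^*g_*\cO_\Gamma$ is the structure sheaf of the fixed locus
$\Gamma\times_{\St}\Nt$. It is a commutative differential graded
$\cO_{\Nt}$-algebra in degrees $\leq0$, and $\iota$ provides it with an
augmentation. The augmentation is an isomorphism on $H^0$, because $g$ is a
closed embedding.

Quillen's filtration, by the derived powers of the augmentation ideal, therefore
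converges \cite[Section 6]{Q}. Its $b$-th term lies in degrees $\leq-b$, and its
$b$-th graded piece is the $b$-th symmetric power of the dual of
$\iota^*\TT_{\Gamma/\St}$. The filtration is functorial, and so equivariant. By
Lemma \ref{lemma-tangent},
\[
\Sym^b(\iota^*\TT_{\Gamma/\St})\otimes\cO(\mu) \ \cong \ \cC_{\mu,b}[-2b],
\]
and this isomorphism raises the dilation weight by $b$.

By Theorem \ref{thm-CM}, the $b$-th graded piece contributes
$\bigoplus_a(V\otimes M^{a,b}_\mu)^{\Gd}$ in degree $2b$, and nothing in other
degrees. The spectral sequence of the filtration is thus concentrated in even
total degrees, and it degenerates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-central}]
The class of $\tau$ is that of $-\mu^*$. Conjugation by an invertible object is
an auto-equivalence of $D_I(\Fl)$, and it fixes $\cZ_\lambda$ up to isomorphism.
Lemma \ref{lemma-conjugacy} and Theorem \ref{thm-bez} therefore give
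\begin{equation}\label{eq-transfer}
\Ext^i(\nabla_\tau,\cZ_\lambda) \ \cong \ 
\Ext^i(\mathcal A_{\mu^*},V_\lambda\otimes\Delta_*\cO).
\end{equation}
Now apply Proposition \ref{prop-ext}.
\end{proof}

\section{The weights}
\label{sec-proof}

We complete the proof of Theorem \ref{thm-main}. By Proposition
\ref{prop-fusion}, it suffices to compute $\cP_\lambda$. The symmetry $-w_0$ of
the root system takes $(\lambda,\mu)$ to $(-w_0\lambda,\mu^*)$, and so
$K_{-w_0\lambda}=K_\lambda$. Since $V_\lambda^*=V_{-w_0\lambda}$, Theorem
\ref{thm-CM} yields
\begin{equation}\label{eq-count}
\sum_{a,b}\dim\big(V_\lambda\otimes M_{\mu^*}^{a,b}\big)^{\Gd}\,q^at^b \ = \ 
\frac{K_\lambda(q,t)}{(1-t)^{r-|J|}}.
\end{equation}
By Proposition \ref{prop-milnor} and Theorem \ref{thm-central}, the summand
indexed by $(a,b)$ contributes to $\IH^{d+2b}_{T,c}(R_\lambda)$. It remains to
find its weight. We do so in Step I up to a constant, which is determined in
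Step II.

\medskip\noindent
{\bf Step I:}
The objects of the braid group are defined over the finite field. So the Weil
structures of Proposition \ref{prop-milnor} can be transported through
(\ref{eq-transfer}). By part 3 of Theorem \ref{thm-bez}, they become isomorphisms
of $\mathcal A_{\mu^*}$ and of $V_\lambda\otimes\Delta_*\cO$ with their pullbacks
under the dilation by $\kappa^{\pm1}$. Each differs from the natural equivariant
structure by an automorphism.

The object $\mathcal A_{\mu^*}$ is invertible, so its automorphisms are scalars.
The endomorphism ring of $V_\lambda\otimes\Delta_*\cO$ is
$(\mathrm{End}(V_\lambda)\otimes\CC[\Nt])^{\Gd}$. It is non-negatively graded,
and its part of weight zero consists of scalars. Frobenius is therefore
triangular with respect to the dilation grading on (\ref{eq-transfer}). On the
graded piece of dilation weight $j$, it acts by $C\kappa^{\pm j}$. The constant
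$C$ depends neither on $j$ nor on $i$, and the sign does not depend on $\lambda$.

To find the sign, take $\lambda=0$. Then $K_0=1$, so the group
$\Ext^2=H^2_T(pt)$ has $(a,b)=(0,1)$ and dilation weight $-1$. Frobenius acts on
it by $\kappa$ times its eigenvalue on $\Ext^0$. We conclude that, in general,
the summand indexed by $(a,b)$ has eigenvalue $C\kappa^{b-a}$. Its weight is thus
$2b-2a$ plus a constant. Together with (\ref{eq-count}), this shows that
\begin{equation}\label{eq-up-to-shift}
\cP_\lambda(q,t) \ = \ q^{\delta}\,\frac{K_\lambda(q,t)}{(1-t)^{r-|J|}}
\end{equation}
for some constant $\delta$.

\medskip\noindent
{\bf Step II:}
Set $E(u):=\sum(-1)^i\dim\Gr^W_w\IH^i_c(R_\lambda)\,u^{w/2}$. Its leading term is
$u^d$, because $R_\lambda$ is irreducible of dimension $d$. The spectral sequence
from $H^*_T(pt)\otimes\IH^*_c(R_\lambda)$ to $\IH^*_{T,c}(R_\lambda)$, and the
parity already established, give
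\[
u^{d/2}\,\cP_\lambda(u^{-1},u) \ = \ (-1)^d\,\frac{E(u)}{(1-u)^r}.
\]
We compare the degrees of the two sides at $u=\infty$.

A monomial $q^at^b$ of $P_J(\beta;q,t)$ satisfies $b\leq\hgt(\beta)$. If $\beta$ is
a non-negative integral combination of simple roots, then $t^{\hgt(\beta)}$ occurs
with coefficient $1$. This applies to $\beta=\lambda-\mu$, since a dominant weight
has non-negative root coordinates. The terms of (\ref{eq-K}) with $w\neq1$ involve
elements $\beta$ of smaller height. Hence $K_\lambda(u^{-1},u)$ has degree
$\hgt(\lambda-\mu)$, which equals $(d-|J|)/2$ by Lemma \ref{lemma-J}. Using
(\ref{eq-up-to-shift}), we obtain
\[
\frac d2-\delta+\frac{d-|J|}2-(r-|J|) \ = \ d-r .
\]
Thus $\delta=|J|/2$. The last assertion of Theorem \ref{thm-main} now follows
from Theorem \ref{thm-CM}. \qed

\section{Examples}
\label{sec-examples}

We return to complex varieties. Write $h_j:=q^j+q^{j-1}t+\cdots+t^j$, with
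$h_{-1}:=0$.

\subsection{Type A examples}

Sklyanin's original systems correspond to the group $PGL(N)$, with a topological
type which generates the fundamental group. The following is the trigonometric
counterpart of that case.

\begin{cor}\label{cor-PGL}
Let $G=PGL(N)$, and assume that $\sum\lambda_i$ generates $\Lambda/Q$. Then $T$
acts on $R(\orb)$ with finite stabilizers. The quotient stack $X$, of dimension
$d'=d-N+1$, satisfies
\[
\sum_{i,w}\dim\Gr^W_w\IH^i_c(X)\ q^{(i-w)/2}t^{(i-d')/2} \ = \ 
\sum_\lambda[V:V_\lambda]\,K_\lambda(q,t).
\]
In particular, $X$ has no odd intersection cohomology.
\end{cor}

\begin{proof}
An automorphism of the generic bundle $\tau=t_\nu w$ acts on the two Borel
reductions through elements of $T$ which differ by $w$. A co-character fixing a
point of $R(\orb)$ acts on $P_k$, and it does so through the same element at $0$
and at $\infty$. It is thus fixed by $w$. Here $w$ is an $N$-cycle, so the
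co-character is trivial.

The space $ET$ is approximated by products of $r$ punctured affine spaces. The
lowest compactly supported cohomology of such a product is one dimensional, of
degree $r$ and weight $0$. Hence $\IH^i_{T,c}(R(\orb))\cong\IH_c^{i-r}(X)$. Now
apply Theorem \ref{thm-main}, with $J=\Pi$. The dimension
$d'=2\hgt(\sum\lambda_i-\mu)$ is even.
\end{proof}

\begin{example}
Let $G=PGL(2)$, and let $\omega$ be the fundamental weight. Only $w=1$
contributes to (\ref{eq-K}), and
\[
K_{(2j+1)\omega}=h_j,\qquad K_{2j\omega}=h_j-qt\,h_{j-1}.
\]
For three points labeled by $\omega$, the quotient $X$ is a surface with
polynomial $q+t+2$. For one point labeled by $2\omega$, the phase space is the
surface $xy=(u-1)^2$, $u\neq0$, and its series is $q+t/(1-t)$.
\end{example}

\begin{example}
Let $\lambda$ be the $k$-th fundamental weight of $SL(N)$, so that $R_\lambda$ is
the top open positroid variety in $\Gr(k,N)$. For $\Gr(2,5)$ we have
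$\lambda-\mu=\alpha_2$ and $K_\lambda=q+t$. For $\Gr(3,7)$ we have
$\lambda-\mu=\alpha_2+\alpha_3+\alpha_4$. The elements $1$, $s_2$, $s_4$ and
$s_2s_4$ contribute, and $K_\lambda=h_3+qt$. These are the rational $q,t$-Catalan
numbers of the pairs $(2,3)$ and $(3,4)$, in agreement with \cite{GL}.
\end{example}

\subsection{Examples of types B, C and G}

In the first three rows below, $Y_\lambda$ is a flag variety. In the last row
$V_\lambda$ is the seven dimensional representation, and $Y_\lambda$ is singular.
The simple roots of $\Gd$ are numbered as in Bourbaki.

\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{|c|c|c|c|l|}
\hline
\Gd & Y_\lambda & J & \lambda-\mu & \cP_\lambda(q,t)\\
\hline
Sp(4) & \text{quadric in }\PP^4 & \{\alpha_2\} & \alpha_1 &
q^{1/2}\big(q+\frac{t}{1-t}\big)\\
Sp(6) & \text{quadric in }\PP^6 & \{\alpha_3\} & \alpha_1+\alpha_2 &
q^{1/2}\big(q+\frac{t}{1-t}\big)^2\\
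Spin(7) & LG(3,6) & \{\alpha_1,\alpha_3\} & \alpha_2+\alpha_3 &
q\big(q^2+qt+\frac{t^2}{1-t}\big)\\
G_2 & \text{dimension }6 & \emptyset & 2\alpha_1+\alpha_2 &
q^3+q^2t+\frac{qt(1+2t)}{1-t}+\frac{t^3}{(1-t)^2}\\
\hline
\end{array}
\]

For $G_2$, the elements $1$, $s_1$ and $s_2$ contribute to (\ref{eq-K}), and
\[
K_\lambda \ = \ h_3+qt-2qt\,h_2+q^2t^2h_1 .
\]
The negative coefficients disappear upon division by $(1-t)^2$, as they must.
Setting $q=0$ leaves $t^3$, the generalized exponent given by Theorem
\ref{thm-lusztig}.

\end{document}
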